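\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\allowdisplaybreaks[1]

\begin{document}

\title[Whitham Theory for the Benjamin-Ono Equation]{Transport and Rigidity of Local Spectrum and the Whitham Theory for the Benjamin-Ono Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Benjamin-Ono equation is analyzed in the limit of small dispersion. For all bounded, square integrable initial data of locally bounded variation, and at all times, the solution is shown to be locally asymptotic in $L^2$ to a multi-phase wave whose parameters are the branches of the multivalued solution of the Burgers equation. An analogous result is proven for data that are already modulated multi-phase waves, with no restriction on time or on changes in the number of phases. The main step is an extension of Wu's identity from the eigenvectors of the Lax operator to its resolvent. It confines a local density of states to $[0,1]$, and it identifies the potential when this density is the indicator of finitely many intervals.
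\end{abstract}

\maketitle

\section{Introduction}

We consider real solutions of the Benjamin-Ono equation with a small parameter $0<\ep<1$,
\begin{equation}\label{eq: BO}
u_t+2uu_x-\ep Hu_{xx}=0,\qquad H\varphi(x)=\text{P.V.}\frac1\pi\int_\R\frac{\varphi(y)}{x-y}~dy.
\end{equation}
This model of long internal waves in a deep fluid is due to Benjamin \cite{Ben} and Ono \cite{Ono}. By a theorem of Ionescu and Kenig \cite{IK}, it has a global flow on $L^2(\R)$ that preserves the norm and the space $H^\infty$, and depends continuously on the data, locally uniformly in time. See also Killip, Laurens and Vi\c{s}an \cite{KLV}.

When $\ep=0$, \eqref{eq: BO} is the Burgers equation, whose solutions break. For small $\ep$ the shock is replaced by oscillations of wavelength $O(\ep)$. Whitham's theory \cite{Whi} predicts that such oscillations are locally given by exact multi-phase solutions with slowly varying parameters. For the Korteweg-de Vries equation this picture was developed by Gurevich and Pitaevskii \cite{GP} and Flaschka, Forest and McLaughlin \cite{FFM}, and was studied by inverse scattering by Lax and Levermore \cite{LL}, Venakides \cite{Ven} and Deift, Venakides and Zhou \cite{DVZ}. The multi-phase solutions of \eqref{eq: BO} were found by Satsuma and Ishimori \cite{SI}. Dobrokhotov and Krichever \cite{DK} derived their modulation equations, which are uncoupled Burgers equations. Matsuno \cite{Mat} and Jorge, Minzoni and Smyth \cite{JMS} applied these equations formally to the small dispersion problem.

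Most rigorous work on \eqref{eq: BO} concerns the weak limit of $u$. It was found by Miller and Xu \cite{MX} for a class of positive data, by Gassot \cite{Gas} for bell shaped periodic data, and by G\'erard \cite{Ger2} for all data in $L^2\cap L^\infty$. See also Chen \cite{Che}. The weak limit does not describe the oscillations. The closest result to ours is that of Blackstone, Gassot, G\'erard and Miller \cite{BGGM}, who confirmed the multi-phase description, with explicit phases and away from caustics, for generic rational data. A recent survey is \cite{GGM}. To our knowledge the description has not been justified for general data, or for data that oscillate from the start. This paper does both, up to the values of the phases.

Let $\hat f(\xi)=\int e^{-ix\xi}f~dx$ and $(f,g)=\int f\bar g~dx$. Let $C_+$ be the projection onto the Hardy space $H^+$ of $L^2$ functions with $\hat f$ supported on $[0,\infty)$, and write $u_+=C_+u$ and $D=\frac1i\partial_x$. The Lax pair of Nakamura \cite{Nak} and Bock and Kruskal \cite{BK} acts on $H^+$ by
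\begin{equation}
L_u\varphi=\ep D\varphi-C_+(u\varphi),\qquad B_u\varphi=\frac\ep i\varphi_{xx}+2u_+'\varphi-2\partial_xC_+(u\varphi).
\end{equation}
$L_u$ is self-adjoint on $H^+\cap H^1$. For $H^\infty$ solutions of \eqref{eq: BO} the operators $L_{u(t)}$ are unitarily equivalent, and
\begin{equation}\label{eq: Lax}
\partial_tL_u=[B_u,L_u],\qquad \partial_tu_+=B_uu_+
\end{equation}
(see \cite{Wu,Ger1,KLV}). To prove that the negative eigenvalues of $L_u$ are simple, Wu \cite{Wu} showed that an eigenvector $\varphi$ with eigenvalue $\lambda<0$ satisfies
\begin{equation}\label{eq: Wu}
\bigg|\int_\R u\varphi~dx\bigg|^2=2\pi\ep|\lambda|\int_\R|\varphi|^2~dx.
\end{equation}
His proof differentiates the eigenvalue equation in the frequency variable and keeps the boundary term at zero frequency. We apply this computation to the resolvent. The outcome, Lemma \ref{lem: identity}, drives the whole argument.

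We now describe the waves. A \emph{band set} is a set that agrees up to a null set with
\begin{equation}
E=(a_1,b_1)\cup\dots\cup(a_N,b_N)\cup(a_{N+1},\infty),\qquad a_1<b_1<a_2<\dots<b_N<a_{N+1},
\end{equation}
where $N\ge0$. Below, $j$ runs from $1$ to $N$ and $l$ from $1$ to $N+1$. Put $k_j=b_j-a_j$, $\omega_j=b_j^2-a_j^2$, and
\begin{equation}
h_E(z)=\frac{\prod_j(b_j-z)}{\prod_l(a_l-z)}=\sum_l\frac{\nu_l}{a_l-z}.
\end{equation}
The $\nu_l$ are positive and have sum 1. Define two square matrices of size $N+1$ by
\begin{equation}
O_{jl}=\frac{\sqrt{\nu_l}}{\sqrt{h_E'(b_j)}\,(a_l-b_j)},\qquad O_{N+1,l}=\sqrt{\nu_l},\qquad Q=\diag(q_1,\dots,q_N,0).
\end{equation}
For $\theta\in\T^N$ let $q_j=e^{i(k_jX+\omega_jT+\theta_j)}$ and
\begin{equation}\label{eq: wave}
U_E(T,X;\theta)=\sum_jb_j-\sum_la_l-2\im\partial_X\log\det(O-Q).
\end{equation}
Eliminating the last row and column gives the determinant of \cite{DK}, so these are the $N$-phase solutions of \eqref{eq: BO} with $\ep=1$. All the properties that we use are proven in Lemma \ref{lem: waves}. For $N=0$ the wave is the constant $-a_1$. For $N=1$ it is Benjamin's periodic wave
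\begin{equation}\label{eq: one phase}
U_E=-a_2+\frac{k_1(1-r^2)}{1+r^2+2r\cos(k_1X+\omega_1T+\theta_1)},\qquad r^2=\frac{a_2-b_1}{a_2-a_1}.
\end{equation}
Given a solution $u^\ep$ of \eqref{eq: BO} and a band set $E(t,x)$, we measure their local distance by
\begin{equation}
d_R^\ep(t,x)^2=\min_\theta\int_{-R}^R\int_{-R}^R\big|u^\ep(t+\ep T,x+\ep X)-U_{E(t,x)}(T,X;\theta)\big|^2~dX~dT.
\end{equation}

\begin{thm}\label{thm: 1}
Suppose $u_0\in L^2(\R)\cap L^\infty(\R)$ is locally of bounded variation. Let $u^\ep$ solve \eqref{eq: BO} with $u^\ep(0)=u_0$, and let
\begin{equation}
E(t,x)=\{\lambda:\lambda+u_0(x+2t\lambda)>0\}.
\end{equation}
For every $t\in\R$, $E(t,x)$ is a band set for almost every $x$, and for every $R>0$
\begin{equation}
\lim_{\ep\to0}\int_\R d_R^\ep(t,x)^2~dx=0.
\end{equation}
\end{thm}

The numbers $-a_l,-b_j$ are the solutions $v$ of $v=u_0(x-2tv)$, where the jumps in the graph of $u_0$ are filled in. They are thus the branches of the multivalued Burgers solution. Theorem \ref{thm: 1} is a special case of our main result. Let $\chi_E$ be the indicator of $E$, let $\chi_+=\chi_{(0,\infty)}$, and set
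\begin{equation}
m(E)=2\int_\R|\lambda|\,|\chi_E-\chi_+|~d\lambda.
\end{equation}
For a band set this will turn out to be the mean of $U_E^2$.

\begin{thm}\label{thm: 2}
Let $u^\ep$ solve \eqref{eq: BO} with data $u_0^\ep$ that are bounded in $L^2(\R)\cap L^\infty(\R)$. Suppose there is a measurable family of band sets $E_0(x)$ such that, as $\ep\to0$,
\begin{enumerate}
\item for every $R$, the function
\[\Delta_R^\ep(x)=\min_\theta\int_{-R}^R|u_0^\ep(x+\ep X)-U_{E_0(x)}(0,X;\theta)|^2~dX\]
tends to zero locally in measure;
\item $\|u_0^\ep\|_2^2\to\int_\R m(E_0(x))~dx$.
\end{enumerate}
Let
\begin{equation}\label{eq: Et}
E(t,x)=\{\lambda:\lambda\in E_0(x+2t\lambda)\},
\end{equation}
and let $\Gamma_t$ be the set of $x$ for which $E(t,x)$ is a band set. Then for all $t$ and $R$, $d_R^\ep(t,\cdot)\to0$ locally in measure on $\Gamma_t$. If $\Gamma_t$ has full measure, the convergence holds in $L^2(\R)$.
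\end{thm}

Section \ref{sec: transport} shows that a local density of states is transported according to \eqref{eq: Et}. Section \ref{sec: rigidity} recovers the wave from this density. Some comments on the statements are in order. Where the endpoints of $E(t,x)$ are smooth, \eqref{eq: Et} says that each of them solves $\lambda_t=2\lambda\lambda_x$. These are the modulation equations of \cite{DK}, and \eqref{eq: Et} continues their solution through every change of $N$. Theorem \ref{thm: 2} also applies to every fixed $u_0\in L^2\cap L^\infty$, with no regularity. Jumps are allowed even in Theorem \ref{thm: 1}. For example, if $u_0=c\chi_{(-\ell,0)}$ and $0<x<2ct<\ell$, the local profile is \eqref{eq: one phase} with $a_2=0$, $r^2=x/(2ct)$ and $k_1=c(1-r^2)$. This is the dispersive shock predicted by modulation theory.

Several ingredients have precedents. The operator form of Wu's computation, a commutator with the position operator, was used by Sun \cite{Sun}, by G\'erard \cite{Ger1} and in \cite{KLV}. The exponential representation \eqref{eq: exp} was linked to the periodic Lax operator by Nazarov and Sklyanin \cite{NS}, G\'erard and Kappeler \cite{GK} and Moll \cite{Mol}. The sets $E(t,x)$ are implicit in the weak limit of \cite{Ger2}. Passing from weak to strong convergence when the limit is an indicator is a standard device for kinetic formulations \cite{LPT}.

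Our method determines neither the phase $\theta$ nor a rate of convergence, so for generic rational data \cite{BGGM} gives finer information. The value of the phase is not needed for the limiting distribution of $u^\ep$ when $N\le2$, or more generally in the absence of resonances (Corollary \ref{cor: Young}). Finding the phase for rough data, and describing the solution outside $\Gamma_t$, are left open.

\section{Transport of the Local Spectrum}\label{sec: transport}

From now on the hypotheses of Theorem \ref{thm: 2} are in force, and $M$ bounds the $L^2$ and $L^\infty$ norms of $u_0^\ep$. By mollifying each $u_0^\ep$ on a sufficiently small scale, we change the solution by at most $\ep$ in $L^2$ for $|t|\le1/\ep$. This affects neither the hypotheses nor the conclusions, so we assume $u^\ep(t)\in H^\infty$. We write $u=u^\ep(t)$ and $L=L_u$. By unitary equivalence, $L\ge-M$ at all times. The letter $\kappa$ always denotes a number $\ge2M+1$, and constants may depend on $M$ and $\kappa$.

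Functions in $H^+$ are extended to the upper half plane $\C_+$. For $\zeta\in\C_+$ let
\begin{equation}
S_\zeta(y)=\frac{i}{2\pi(y-\bar\zeta)},\qquad P_\zeta(y)=\frac{|S_\zeta(y)|^2}{\|S_\zeta\|_2^2}=\frac{\im\zeta}{\pi|y-\zeta|^2},\qquad P_\zeta[f]=\int_\R P_\zeta f~dy.
\end{equation}
Then $f(\zeta)=(f,S_\zeta)$ for $f\in H^+$, and $C_+(\bar\phi S_\zeta)=\overline{\phi(\zeta)}S_\zeta$ for bounded holomorphic $\phi$. The Jost solution of Fokas and Ablowitz \cite{FA} is
\begin{equation}
W_\kappa=1+(L+\kappa)^{-1}u_+.
\end{equation}

\begin{lemma}\label{lem: identity}
For $\zeta,\zeta'\in\C_+$,
\begin{equation}\label{eq: identity}
\ep\big((L+\kappa)^{-2}S_{\zeta'}\big)(\zeta)-i(\zeta-\bar\zeta')\big((L+\kappa)^{-1}S_{\zeta'}\big)(\zeta)=\frac{W_\kappa(\zeta)\overline{W_\kappa(\zeta')}}{2\pi\kappa}.
\end{equation}
\end{lemma}
\begin{proof}
Both sides are continuous in $u\in L^2\cap L^\infty$, so we may take $u$ in the Schwartz class. Let $f=(L+\kappa)^{-1}S_{\zeta'}$. For $\xi>0$,
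\begin{equation}\label{eq: Fourier}
(\ep\xi+\kappa)\hat f(\xi)-\widehat{uf}(\xi)=e^{-i\bar\zeta'\xi}.
\end{equation}
Since $\widehat{uf}\in H^1$, the function $\hat f$ is in $H^1(0,\infty)$, and $\hat f_1=\chi_+\hat f'$ defines an element $f_1$ of the domain of $L$. Let $c=\hat f(0+)$. The jump of $\hat f$ at zero gives $\widehat{uf}\,'=\widehat{uf_1}+\frac c{2\pi}\hat u$. Differentiating \eqref{eq: Fourier} and applying the resolvent, we get
\begin{equation}
f_1=-\ep(L+\kappa)^{-1}f+\frac c{2\pi}(W_\kappa-1)-i\bar\zeta'f.
\end{equation}
On the other hand, integration by parts gives $f_1(\zeta)=-\frac c{2\pi}-i\zeta f(\zeta)$. Hence the left side of \eqref{eq: identity} equals $\frac c{2\pi}W_\kappa(\zeta)$. Finally, \eqref{eq: Fourier} at $\xi=0$ reads $\kappa c=1+(f,u_+)=\overline{W_\kappa(\zeta')}$.
\end{proof}

Continuing \eqref{eq: identity} in $\kappa$ and comparing the double poles at an eigenvalue gives back \eqref{eq: Wu}.

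Let $\nu_\zeta$ be the spectral measure of $L$ in the unit vector $S_\zeta/\|S_\zeta\|_2$. Denote its first two moments by $\mu_1,\mu_2$, and put $h_\zeta(z)=\int(\lambda-z)^{-1}d\nu_\zeta$ and $\sigma=\ep/\im\zeta$. For $\zeta=\zeta'$, \eqref{eq: identity} becomes
\begin{equation}\label{eq: diagonal}
|W_\kappa(\zeta)|^2=\int\left(\frac{\kappa}{\lambda+\kappa}+\frac{\sigma\kappa}{2(\lambda+\kappa)^2}\right)d\nu_\zeta(\lambda).
\end{equation}
We have $\|\ep DS_\zeta\|_2\le\sigma\|S_\zeta\|_2$ and $C_+(uS_\zeta)=(u_++\overline{u_+(\zeta)})S_\zeta$. It follows that
\begin{equation}\label{eq: moments}
\mu_1=\frac\sigma2-P_\zeta[u],\qquad 2\mu_2=P_\zeta[u^2]+P_\zeta[u]^2+O\big(\sigma^2+\sigma P_\zeta[u^2]^{1/2}\big).
\end{equation}
By \eqref{eq: diagonal} and Jensen's inequality,
\begin{equation}\label{eq: W bounds}
\frac{\kappa}{\kappa+\mu_1}\le|W_\kappa(\zeta)|^2\le\kappa(1+\sigma),\qquad 1\le\frac{|W_\kappa(\zeta)|^2}{\kappa h_\zeta(-\kappa)}\le1+\sigma.
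\end{equation}
In particular $F_\kappa=\log|W_\kappa|^2$ is harmonic in $\C_+$. On each half plane $\im\zeta\ge\eta>0$ it is bounded, uniformly in $t$ and $\ep$.

We next recall the exponential representation \cite{AD}. If $h$ is the transform $\int(\lambda-z)^{-1}d\nu$ of a probability measure on $[-M,\infty)$, then $\frac1\pi\arg h(\lambda+i0)$ lies in $[0,1]$ and vanishes for $\lambda<-M$, and
\begin{equation}\label{eq: exp}
\log\big(\kappa h(-\kappa)\big)=\int_\R\frac{g(\lambda)}{\lambda+\kappa}~d\lambda,\qquad g=\frac1\pi\arg h(\cdot+i0)-\chi_+.
\end{equation}
Note that $\lambda g\le0$. If the second moment is finite, expanding as $\kappa\to\infty$ gives
\begin{equation}\label{eq: g moments}
\int g~d\lambda=-\mu_1,\qquad 2\int|\lambda g|~d\lambda=2\mu_2-\mu_1^2.
\end{equation}
For $h=h_E$ the measure is $\nu_E=\sum\nu_l\delta_{a_l}$, and $g=\chi_E-\chi_+$.

Set $\delta=\sqrt\ep$, and let $g^\ep(t,x,\cdot)$ be the function $g$ associated with $h_{x+i\delta}$ at time $t$. We think of $g^\ep+\chi_+\in[0,1]$ as the local density of states. By \eqref{eq: moments}--\eqref{eq: g moments}, with $\zeta=x+i\delta$,
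\begin{gather}
\int\frac{g^\ep}{\lambda+\kappa}~d\lambda=F_\kappa(\zeta)+O(\delta),\qquad \int g^\ep~d\lambda=P_\zeta[u]+O(\delta),\label{eq: g1}\\
2\int|\lambda g^\ep|~d\lambda=P_\zeta[u^2]+O\big(\delta+\delta P_\zeta[u^2]\big).\label{eq: g2}
\end{gather}
By \eqref{eq: g2}, the integral of $|g^\ep|$ over $\lambda>\Lambda$ against a bounded integrable weight in $x$ is $O(1/\Lambda)$. Large values of $\lambda$ therefore never obstruct the limits taken below.

To compute $g^\ep$ at $t=0$ we need the algebra behind \eqref{eq: wave}. For any $\alpha\in\C^{N+1}$ let
\begin{equation}
\Psi_z=\sum_l\frac{\sqrt{\nu_l}\,\alpha_l}{a_l-z},\qquad \beta_j=(O\alpha)_j=\frac{\Psi_{b_j}}{\sqrt{h_E'(b_j)}}.
\end{equation}
If $\tilde\Psi,\tilde\beta$ come from a second vector $\tilde\alpha$, then a comparison of residues gives
\begin{equation}\label{eq: partial fractions}
\frac{\Psi_z\overline{\tilde\Psi_{\bar z}}}{h_E(z)}=\sum_l\frac{\alpha_l\overline{\tilde\alpha_l}}{a_l-z}-\sum_j\frac{\beta_j\overline{\tilde\beta_j}}{b_j-z}.
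\end{equation}
Let $e$ be the last basis vector of $\C^{N+1}$, and let $\bar a=\sum a_l\nu_l$.

\begin{lemma}\label{lem: waves}
The matrix $O-Q$ is invertible whenever all $|q_j|\le1$. Let $\alpha=(O-Q)^{-1}e$ and $\psi_l=\sqrt{\nu_l}\,\alpha_l$. Then $\sum\psi_l=1$, and $\psi_l=\nu_l$ at $q=0$. With $q$ as in \eqref{eq: wave}, the following hold.
\begin{enumerate}
\item $U_E=\bar a-2\re\sum a_l\psi_l$.
\item The mean of $U_E^2$ over $|X|\le R$ tends to $m(E)$ as $R\to\infty$, uniformly in $T,\theta$.
\item $(D_X-U_E-a_l)\psi_l$ is the complex conjugate of a function of $q$ that is holomorphic near the closed polydisc and vanishes at $q=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $s=(\sqrt{\nu_l})=O^Te$, $A=\diag(a_l)$, $K=\diag(k_1,\dots,k_N,0)$ and $J=a_{N+1}-A-K$. Thus $J$ has entries $a_{N+1}-b_j$ and $0$. The coefficients of $z^{-1}$ and $z^{-2}$ at infinity in \eqref{eq: partial fractions} show that $O$ is orthogonal and that
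\begin{equation}\label{eq: rank two}
O^TJO-J-K=Ass^T+ss^TA-(a_{N+1}+\bar a)ss^T.
\end{equation}
If $(O-Q)\alpha=0$, then $s^T\alpha=0$, and \eqref{eq: rank two} gives
\[\sum_j(a_{N+1}-b_j)|q_j\alpha_j|^2=\sum_j(a_{N+1}-a_j)|\alpha_j|^2.\]
So all $\alpha_j$ vanish, and then so does $\alpha_{N+1}$. Hence $V=(O-Q)^{-1}$ exists. For $\alpha=Ve$ we have $s^T\alpha=1$, and $\alpha=s$ at $q=0$.

Now let all $|q_j|=1$. From $VO=I+VQ$, $OO^T=I$ and $QQ^*=I-ee^T$ we get
\begin{equation}\label{eq: Gram}
\alpha\alpha^*=I+VQ+(VQ)^*.
\end{equation}
Since $\partial_X\log\det(O-Q)=-i\tr(VQK)$, this shows $U_E=-a_{N+1}+\alpha^*K\alpha$. Evaluating the quadratic form \eqref{eq: rank two} on $\alpha$ turns this into (1).

Because every $k_j$ is positive, the mean in $X$ of a function holomorphic near the closed polydisc is its value at $q=0$. By \eqref{eq: Gram}, the mean of $\alpha\alpha^*$ is $I$. Thus $\sum a_l\psi_l$, its square and its squared modulus have means $\bar a$, $\bar a^2$ and $\sum a_l^2\nu_l$. The mean of $U_E^2$ is $2\sum a_l^2\nu_l-\bar a^2$, which is $m(E)$ by \eqref{eq: g moments}.

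Finally, $D_X\alpha=VQK\alpha$, so \eqref{eq: Gram} gives $(D_X-U_E-A)\alpha=J\alpha-Q^*V^*K\alpha$. Since $JQ\alpha=JO\alpha$,
\[J\alpha=Q^*V^*(O^T-Q^*)JQ\alpha=Q^*V^*(O^TJO-J)\alpha.\]
Use \eqref{eq: rank two} and $Q^*V^*s=Q^*e=0$ to obtain $(D_X-U_E-A)\alpha=Q^*V^*As$. This is (3).
\end{proof}

Replacing $X$ by $Z\in\C_+$ in (1) gives the bounded harmonic extension of the wave, which we denote by $U_E(T,Z;\theta)$. Let
\begin{equation}
g(t,x,\lambda)=\chi_{E(t,x)}(\lambda)-\chi_+(\lambda).
\end{equation}

\begin{lemma}\label{lem: initial}
For almost every $x$, $E_0(x)\subset[-M,\infty)$. Moreover, $g^\ep(0)\to g(0)$ weak-$*$ in $L^\infty(dx\,d\lambda)$.
\end{lemma}
\begin{proof}
It suffices to argue along a sequence for which $\Delta_R^\ep(x)\to0$ for all $R$ and almost every $x$. Fix such an $x$ and $Y\ge1$. Let $\zeta=x+i\ep Y$ and $R=Y^3$, and take the phase that minimizes $\Delta_R^\ep(x)$. Regard the corresponding $U=U_{E_0(x)}$ and $\psi_l$ as functions of $y=x+\ep X$. Then
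\begin{equation}
(L-a_l)(\psi_lS_\zeta)=C_+\big(S_\zeta(\ep D-U-a_l)\psi_l\big)+\psi_l\,\ep DS_\zeta-C_+\big((u-U)\psi_lS_\zeta\big).
\end{equation}
We estimate the norms of the three terms relative to $\|S_\zeta\|_2$, with constants depending on $x$. The first is exponentially small in $Y$ by Lemma \ref{lem: waves}(3). The second is $O(1/Y)$. The third is at most $C(\Delta_R^\ep(x)+Y/R)^{1/2}$. Also $\psi_l(\zeta)=\nu_l+O(1/Y)$. Thus $\psi_lS_\zeta$ is an approximate eigenvector, which forces $a_l\ge-M$. Since $S_\zeta=\sum\psi_lS_\zeta$, we get
\[\limsup_{\ep\to0}|h_\zeta(-\kappa)-h_{E_0(x)}(-\kappa)|\le C(x)/Y.\]
By \eqref{eq: W bounds}, a bound of the same form holds for $F_\kappa(x+i\ep Y)-\log(\kappa h_{E_0(x)}(-\kappa))$.

At $t=0$ the function $F_\kappa$ is uniformly bounded on $\im\zeta\ge\ep$, because $|u|\le M$. Apply the Poisson formula from the line $\im\zeta=\ep Y$, and let $\ep\to0$ and then $Y\to\infty$. We find that $F_\kappa(\zeta)\to P_\zeta[\log(\kappa h_{E_0}(-\kappa))]$, locally uniformly in $\C_+$. By \eqref{eq: exp} and \eqref{eq: g1}, any weak-$*$ limit of $g^\ep(0)$ has the same transform in $(\zeta,\kappa)$ as $g(0)$. Poisson and Stieltjes transforms are injective, so the limit is $g(0)$.
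\end{proof}

\begin{prop}\label{prop: transport}
Let $t_\ep\to t$. Then for every bounded interval $I$,
\begin{equation}\label{eq: strong g}
\int_I\int_\R|g^\ep(t_\ep,x,\lambda)-g(t,x,\lambda)|~d\lambda~dx\to0.
\end{equation}
For every bounded continuous $\phi$,
\begin{equation}\label{eq: mass}
\int_\R\phi(x)\,u^\ep(t_\ep,x)^2~dx\to\int_\R\phi(x)\,m(E(t,x))~dx.
\end{equation}
\end{prop}
\begin{proof}
By \eqref{eq: Lax}, $\partial_tW_\kappa=B_u(W_\kappa-1)$. We also have $C_+(u(W_\kappa-1))=(\ep D+\kappa)(W_\kappa-1)-u_+$. Therefore
\begin{equation}\label{eq: W evolution}
\partial_tW_\kappa=i\ep W_\kappa''-2\kappa W_\kappa'+2u_+'W_\kappa
\end{equation}
on $\R$, and hence in $\C_+$. By \eqref{eq: W bounds} and Cauchy's estimates, on each half plane $\im\zeta\ge\eta$,
\begin{equation}\label{eq: F evolution}
\partial_tF_\kappa=-2\kappa\,\partial_xF_\kappa+2\partial_xP_\zeta[u]+O(\ep),\qquad x=\re\zeta.
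\end{equation}
Evaluate this at $\zeta+i\delta$, and express the terms through \eqref{eq: g1} and the Poisson formula. Since $2-\frac{2\kappa}{\lambda+\kappa}=\frac{2\lambda}{\lambda+\kappa}$, we obtain
\begin{equation}
\int_\R\left(P_\zeta[g^\ep(t_\ep)]-P_\zeta[g^\ep(0)]-2\lambda\int_0^{t_\ep}\partial_xP_\zeta[g^\ep(t')]~dt'\right)\frac{d\lambda}{\lambda+\kappa}\to0.
\end{equation}
Pass to a sequence along which $g^\ep\to\tilde g$ weak-$*$ in $L^\infty(dt\,dx\,d\lambda)$, and let $g_*$ be any weak-$*$ limit of $g^\ep(t_\ep)$. By Lemma \ref{lem: initial} and the injectivity of the Stieltjes transform,
\[P_\zeta[g_*]-P_\zeta[g(0)]=2\lambda\int_0^t\partial_xP_\zeta[\tilde g(t')]~dt'\quad\text{for almost every }\lambda.\]
So $g_*$ depends only on $t$, is weakly continuous in $t$, and equals $\tilde g(t)$ for almost every $t$. It is then a weak solution of $\partial_tg_*=2\lambda\partial_xg_*$ with initial value $g(0)$. Hence $g_*=g(t)$.

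The functions $g^\ep(t_\ep)+\chi_+$ take values in $[0,1]$ and converge weakly to an indicator. They therefore converge in $L^1_{loc}$, and \eqref{eq: strong g} follows from \eqref{eq: g2}.

For $0\le\phi\in C_c$, \eqref{eq: g2} and Fatou's lemma show that the lower limit of the left side of \eqref{eq: mass} is at least the right side. The total masses converge, by hypothesis (2), because neither $\int u^2~dx$ nor $\int m(E(t,x))~dx$ depends on $t$. These two facts imply \eqref{eq: mass}.
\end{proof}

\section{Rigidity of the Local Spectrum}\label{sec: rigidity}

This section shows that the solution is close to $U_E$ wherever the local density of states is close to $\chi_E$. We first read \eqref{eq: identity} on the real line.

\begin{lemma}\label{lem: rho}
There are positive measures $\rho_y$ on $[-M,\infty)$, $y\in\R$, such that
\begin{equation}
\int\frac{d\rho_y(\lambda)}{(\lambda+\kappa)^2}=\frac{|W_\kappa(y)|^2}{2\pi\kappa},\qquad \ep(\phi(L)S_\zeta,S_\zeta)\le P_\zeta[\rho(\phi)]
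\end{equation}
for all $\kappa$, $\zeta$ and $0\le\phi\in C_c[-M,\infty)$. Here $\rho(\phi)$ is the function $y\mapsto\int\phi~d\rho_y$.
\end{lemma}
\begin{proof}
The vector $f_\zeta=(L+\kappa)^{-1}S_\zeta$ represents the functional $f\mapsto((L+\kappa)^{-1}f)(\zeta)$, and the resolvent maps $H^+$ boundedly into $H^1$. So $f_\zeta$ extends to a bounded, norm continuous function on $\overline{\C_+}$, and it is the Poisson integral of its boundary values $f_y$. Let $\rho_y$ be $\ep(\lambda+\kappa)^2$ times the spectral measure of $f_y$. It does not depend on $\kappa$. When $\zeta=\zeta'\to y$, the second term of \eqref{eq: identity} is $O((\im\zeta)^{1/2})$, which gives the first formula. The second is Jensen's inequality for the convex function $f\mapsto\|\phi(L)^{1/2}(L+\kappa)f\|_2^2$.
\end{proof}

Fix $t$. For $x\in\Gamma_t$ write $E=E(t,x)$ and $\zeta=x+i\delta$. Let $I_l=(b_{l-1},b_l]$, with $b_0=-\infty$ and $b_{N+1}=\infty$, and define
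\begin{equation}
\psi_l^x=\frac{\chi_{I_l}(L)S_\zeta}{S_\zeta},\qquad \phi_x(\lambda)=\min\big(1,\text{dist}(\lambda,E)\big).
\end{equation}
The $\psi_l^x$ are holomorphic in $\C_+$, and their sum is 1.

\begin{lemma}\label{lem: averaged}
Let $t_\ep\to t$. At time $t_\ep$, the following functions of $x$ tend to zero locally in measure on $\Gamma_t$:
\begin{equation}\label{eq: three}
|W_\kappa(\zeta)|^2-\kappa h_E(-\kappa),\qquad P_\zeta\bigg[\Big|\frac{\overline{W_\kappa(\zeta)}}{\kappa}W_\kappa-\sum_l\frac{\psi_l^x}{a_l+\kappa}\Big|^2\bigg],\qquad P_\zeta[\rho(\phi_x)].
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq: strong g} and \eqref{eq: exp}, every sequence of $\ep$'s has a subsequence along which, for almost every $x\in\Gamma_t$, $h_\zeta(-\kappa)\to h_E(-\kappa)$ for all $\kappa$. For such $x$, $\nu_\zeta\to\nu_E$ weakly. The first limit follows from \eqref{eq: W bounds}. Next, \eqref{eq: identity} can be written as
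\begin{equation}\label{eq: off diagonal}
\frac{\overline{W_\kappa(\zeta)}}{\kappa}W_\kappa S_\zeta=(L+\kappa)^{-1}S_\zeta+2\pi\ep S_\zeta(L+\kappa)^{-2}S_\zeta,
\end{equation}
and the last term has norm $O(\delta)\|S_\zeta\|_2$. The second limit thus reduces to
\[\sum_l\int_{I_l}\Big|\frac1{\lambda+\kappa}-\frac1{a_l+\kappa}\Big|^2d\nu_\zeta\to0,\]
which holds because $\nu_E$ is carried by the $a_l$. Taking norms in \eqref{eq: off diagonal} also gives
\begin{equation}
\frac{P_\zeta[|W_\kappa|^2]}{\kappa}\to\frac{h_E'(-\kappa)}{h_E(-\kappa)}=\int_E\frac{d\lambda}{(\lambda+\kappa)^2}
\end{equation}
for all $\kappa$. By Lemma \ref{lem: rho}, the measures $\int P_\zeta(y)\rho_y~dy$ converge vaguely to $\frac1{2\pi}\chi_E~d\lambda$. Since $\phi_x$ vanishes on $E$, the third limit follows.
\end{proof}

Call a compact set $\K\subset\Gamma_t$ \emph{regular} if $N$ and the endpoints of $E(t,x)$ are continuous on it. By Lusin's theorem, $\Gamma_t$ is an increasing union of regular sets and a null set. For $\eta>0$ let $u_\eta(t,x)=P_{x+i\ep\eta}[u(t)]$.

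\begin{prop}\label{prop: rigidity}
For every regular $\K$ and all $\eta,R>0$, the function
\begin{equation}\label{eq: weak distance}
\min_\theta\int_{-R}^R\int_{-R}^R\big|u_\eta(t+\ep T,x'+\ep X)-U_{E(t,x')}(T,X+i\eta;\theta)\big|~dX~dT
\end{equation}
of $x'$ tends to zero in measure on $\K$.
\end{prop}
\begin{proof}
The plan is to magnify the solution near a typical point. In the limit the Jost solution is rational in the spectral parameter, and the resolvent is holomorphic across the gaps of $E$. Then \eqref{eq: identity} becomes a differential equation in the spectral parameter, whose solution must be single valued around each band. This condition is the linear system of Lemma \ref{lem: waves}.

\emph{Choice of the point.} Suppose that, along a sequence $\ep\to0$, \eqref{eq: weak distance} exceeds some $c>0$ on a subset of $\K$ of measure at least $c$. Give the pairs $(x,x')\in\K\times\K$ the measure $P_{x+i(\delta-\ep)}(x')~dx'~dx$. Its $x'$-marginal tends to $\chi_\K$ in $L^1$, and $x-x'\to0$ in measure. The semigroup property gives
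\[\int_\R P_{x+i(\delta-\ep)}(x')\,P_{x'+i\ep}[f]~dx'=P_{x+i\delta}[f].\]
By Markov's inequality, the quantities \eqref{eq: three} tend to zero in measure on pairs, even after the averages $P_\zeta$ are replaced by $P_{x'+i\ep}$. This holds at the times $t+\ep T$ for all rational $T$, and for all rational $\kappa$. Also
\begin{equation}\label{eq: local mass}
\int_{-R}^RP_{x'+i\ep}[u(t+\ep T)^2]~dT
\end{equation}
has integral at most $2RM^2$ in $x'$. We can therefore choose one pair $(x,x')$ for each $\ep$ so that \eqref{eq: weak distance} exceeds $c$, \eqref{eq: local mass} stays bounded, and $x-x'$ and all these countably many quantities tend to zero. Along a subsequence $x$ and $x'$ converge to a point of $\K$. From now on $E$ is the band set at this point.

\emph{The limit of the Jost solution.} For $|T|\le R$, $Z\in\C_+$ and $\zeta=x+i\delta$ let
\[\Psi^\ep_{-\kappa}(T,Z)=\frac1\kappa\overline{W_\kappa(t,\zeta)}\,W_\kappa(t+\ep T,x'+\ep Z).\]
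By \eqref{eq: W bounds}, these functions are locally uniformly bounded. By \eqref{eq: W evolution}, they solve
\begin{equation}\label{eq: Psi evolution}
\partial_T\Psi_z=i\Psi_z''+2z\Psi_z'+2p\Psi_z
\end{equation}
with $z=-\kappa$ and $p=\ep u_+'(t+\ep T,x'+\ep Z)$. The bound on \eqref{eq: local mass} makes $p$ bounded in $L^2(dT)$, locally uniformly in $Z$. Passing to a subsequence, $p$ converges weakly, and $\Psi^\ep_{-\kappa}$ converges locally uniformly for each rational $\kappa$. The limits $\Psi_{-\kappa}$ are holomorphic in $Z$, are $H^1$ in $T$, and solve \eqref{eq: Psi evolution} with the limiting $p$.

Equation \eqref{eq: W evolution} also gives $|\partial_tW_\kappa(\zeta)|\le C\delta^{-3/2}$. Hence $W_\kappa(t+\ep T,\zeta)=W_\kappa(t,\zeta)+O(\ep^{1/4})$. The function inside the second average in \eqref{eq: three} is an element of $H^+$ divided by $S_\zeta$. Its squared modulus at $x'+\ep Z$ is therefore at most $C(Z)$ times its $P_{x'+i\ep}$ average. So for rational $T$,
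\[\Psi^\ep_{-\kappa}(T,Z)-\sum_l\frac{\psi_l^x(x'+\ep Z)}{a_l+\kappa}\to0.\]
Using $N+1$ values of $\kappa$ and inverting a Cauchy matrix, we see that the $\psi_l^x$ converge to fixed linear combinations of the $\Psi_{-\kappa}$. Call these limits $\sqrt{\nu_l}\,\alpha_l(T,Z)$. Then
\begin{equation}\label{eq: rational}
\Psi_z=\sum_l\frac{\sqrt{\nu_l}\,\alpha_l}{a_l-z},\qquad\sum_l\sqrt{\nu_l}\,\alpha_l=1
\end{equation}
for rational $z=-\kappa$, and for all $T$ by continuity. We use \eqref{eq: rational} to define $\Psi_z$ for all $z$. By the first limit in \eqref{eq: three},
\begin{equation}\label{eq: product}
\frac1\kappa W_\kappa(t+\ep T,x'+\ep Z)\overline{W_\kappa(t+\ep T,x'+\ep Z')}\to\frac{\Psi_{-\kappa}(T,Z)\overline{\Psi_{-\kappa}(T,Z')}}{h_E(-\kappa)}.
\end{equation}

\emph{The condition on each band.} Fix a rational $T$ and $Z,Z'\in\C_+$. At time $t+\ep T$, the complex measures
\[\phi\mapsto\ep(\phi(L)S_{x'+\ep Z'},S_{x'+\ep Z})\]
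have bounded total variation. Let $G(z)$ be the integral of $(\lambda-z)^{-1}$ against one of their vague limits. By Lemma \ref{lem: rho}, the third limit in \eqref{eq: three} and the Cauchy-Schwarz inequality, that limit is supported on $\bar E$. So $G$ is holomorphic on the connected set $\C\setminus\bar E$. Put $w=Z-\bar Z'$. By \eqref{eq: identity} and \eqref{eq: product},
\begin{equation}
\frac d{dz}\big(e^{-izw}G(z)\big)=\frac{e^{-izw}}{2\pi}\,\frac{\Psi_z(Z)\overline{\Psi_{\bar z}(Z')}}{h_E(z)}
\end{equation}
for rational $z=-\kappa$, and hence on all of $\C\setminus\bar E$. Integrate over a small loop around $[a_j,b_j]$. The left side gives zero, so by \eqref{eq: partial fractions}
\begin{equation}
e^{-ia_jw}\alpha_j(Z)\overline{\alpha_j(Z')}=e^{-ib_jw}\beta_j(Z)\overline{\beta_j(Z')}.
\end{equation}
By continuity this holds for all $T$. As $Z$ and $Z'$ are arbitrary, there are numbers $c_j(T)$ of modulus one with
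\begin{equation}\label{eq: band relation}
\beta_j=c_j(T)e^{ik_jZ}\alpha_j.
\end{equation}
Together with \eqref{eq: rational}, this says $(O-Q)\alpha=e$ with $q_j=c_j(T)e^{ik_jZ}$. By Lemma \ref{lem: waves}, $\alpha_j\to\sqrt{\nu_j}\ne0$ as $\im Z\to\infty$. In particular $c_j$ is uniquely determined and absolutely continuous.

Both sides of \eqref{eq: Psi evolution} are rational in $z$, so the equation holds for all $z$. Thus $\alpha_j$ solves it with $z=a_j$, and $\beta_j$ solves it with $z=b_j$. Substituting \eqref{eq: band relation} gives $\dot c_j=i(2b_jk_j-k_j^2)c_j=i\omega_jc_j$. Therefore $q_j=e^{i(k_jZ+\omega_jT+\theta_j)}$ for some $\theta\in\T^N$.

\emph{Recovery of the potential.} Let $Z=X+i\eta$ with $|X|\le R$. Expanding \eqref{eq: diagonal} in $\kappa$ and using \eqref{eq: moments}, we get at time $t+\ep T$
\[\big|\kappa(|W_\kappa(x'+\ep Z)|^2-1)-u_\eta(x'+\ep X)\big|\le\frac C\kappa\big(1+P_{x'+i\ep}[u^2]\big),\]
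where $C$ is independent of $\kappa$ and $\ep$. By \eqref{eq: product}, \eqref{eq: rational} and Lemma \ref{lem: waves}(1), the limit of $\kappa(|W_\kappa|^2-1)$ as $\ep\to0$ is $U_E(T,Z;\theta)+O(1/\kappa)$. Integrate in $X$ and $T$, use the bound on \eqref{eq: local mass}, and let $\ep\to0$ and then $\kappa\to\infty$. Since $U_E$ is continuous in the endpoints, \eqref{eq: weak distance} tends to zero at the chosen points. This is a contradiction.
\end{proof}

It remains to remove the smoothing, which we do by comparing $L^2$ norms.

\begin{proof}[Proof of Theorem \ref{thm: 2}]
Fix $R$ and a regular set $\K$. Write $m(x)=m(E(t,x))$ and
\[\|f\|_*^2=\frac1{2R}\int_{-R}^R\int_\R|f(t+\ep T,x)|^2~dx~dT.\]
The waves $U_{E(t,x)}$, $x\in\K$, are bounded by some $\Lambda$, and their harmonic extensions at height $\eta$ converge to them uniformly as $\eta\to0$. We denote by $o_\eta(1)$ a quantity independent of $\ep$ that vanishes with $\eta$. Let
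\[v=\chi_\K\max\big(-\Lambda,\min(\Lambda,u_\eta)\big).\]
We use Proposition \ref{prop: rigidity}, bounded convergence, and the $L^1$ continuity of the translates of $\chi_\K$. They give, for every $R'$,
\begin{equation}\label{eq: v close}
\limsup_{\ep\to0}\int_\K\min_\theta\int_{-R}^R\int_{-R'}^{R'}|v(t+\ep T,x+\ep X)-U_{E(t,x)}|^2~dX~dT~dx\le R'o_\eta(1),
\end{equation}
where $o_\eta(1)$ does not depend on $R'$. Divide by $R'$ and let $R'\to\infty$. By Lemma \ref{lem: waves}(2),
\begin{equation}\label{eq: v mass}
\liminf_{\ep\to0}\|v\|_*^2\ge\int_\K m~dx-o_\eta(1).
\end{equation}

Let $\phi$ be Lipschitz, with $0\le\phi\le1$ and $\phi=1$ near $\K$. Then $\phi u_\eta-(\phi u)_\eta\to0$ in $L^2$. Plancherel's theorem gives $\|f-f_\eta\|_2^2\le\|f\|_2^2-\|f_\eta\|_2^2$, and pointwise $|\phi u_\eta-v|^2\le|\phi u_\eta|^2-v^2$. Hence
\[\|\phi u-v\|_*^2\le2\big(\|\phi u\|_*^2-\|v\|_*^2\big)+o(1).\]
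By \eqref{eq: mass} and \eqref{eq: v mass},
\begin{equation}\label{eq: u close}
\limsup_{\ep\to0}\|\phi u-v\|_*^2\le2\int_{\R\setminus\K}\phi^2m~dx+o_\eta(1).
\end{equation}
Combine this with \eqref{eq: v close} for $R'=R$. Let $\eta\to0$, and then let $\phi$ decrease to $\chi_\K$. We obtain $\int_\K(d_R^\ep)^2~dx\to0$, which implies the first assertion.

Suppose now that $\Gamma_t$ has full measure, and take $\phi=1$ in \eqref{eq: u close}. The translates $v(t+\ep T,\cdot+\ep X)$ tend to zero in $L^2(\R\setminus\K)$. By Lemma \ref{lem: waves}(2), the minimum over $\theta$ of the integral of $U_{E(t,x)}^2$ over $[-R,R]^2$ is at most $4R^2m(x)$. Consequently
\[\limsup_{\ep\to0}\int_\R(d_R^\ep)^2~dx\le C_R\int_{\R\setminus\K}m~dx.\]
Since $m$ is integrable, the right side can be made arbitrarily small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: 1}]
Take $E_0(x)=(-u_0(x),\infty)$, so that $U_{E_0(x)}=u_0(x)$ and $m(E_0(x))=u_0(x)^2$. Hypothesis (2) is immediate, and (1) is the continuity of translations in $L^2$. For $t\ne0$, $E(t,x)$ is an affine image of $\{y:y+2tu_0(y)>x\}$. By the coarea formula for functions of bounded variation, this set has locally finite perimeter for almost every $x$. Since $u_0$ is bounded, $E(t,x)$ contains $(M,\infty)$ and misses $(-\infty,-M)$. So it is a band set for almost every $x$, and Theorem \ref{thm: 2} applies.
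\end{proof}

We close with the limiting distribution of the solution. The independence condition below always holds when $N\le2$, because the ratios $\omega_j/k_j=a_j+b_j$ are distinct.

\begin{cor}\label{cor: Young}
In the setting of Theorem \ref{thm: 2}, let $\Omega$ be a bounded measurable set of points $(t,x)$ with $x\in\Gamma_t$. Suppose that on $\Omega$ the vectors $(k_j,\omega_j)$ are linearly independent over $\mathbb Q$. Then for every bounded continuous $\Phi$,
\begin{equation}
\lim_{\ep\to0}\int_\Omega\Phi(u^\ep)~dx~dt=\int_\Omega\int_{\T^N}\Phi\big(U_{E(t,x)}(0,0;\theta)\big)\frac{d\theta}{(2\pi)^N}~dx~dt.
\end{equation}
\end{cor}
\begin{proof}
Up to an error $o(1)$, we may replace $\Phi(u^\ep(t,x))$ by the mean of $\Phi(u^\ep(t+\ep T,x+\ep X))$ over $[-R,R]^2$. By Theorem \ref{thm: 2}, this mean differs from the corresponding mean of $\Phi(U_{E(t,x)})$, for a suitable phase, by a quantity that tends to zero in measure on $\Omega$. As $R\to\infty$, the latter mean tends to the integral over $\T^N$, uniformly in the phase, by Weyl's equidistribution theorem. Dominated convergence completes the proof.
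\end{proof}

\end{document}
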